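\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\renewcommand{\theequation}{\Roman{equation}}

\newcommand\N{\mathbb{N}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\OO{\mathcal{O}}
\newcommand\oo{\mathfrak{o}}
\newcommand\fM{\mathfrak{M}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fd{\mathfrak{d}}
\newcommand\kk{\boldsymbol{k}}
\newcommand\sh{\mathrm{sh}}
\DeclareMathOperator\Th{Th}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\rv{rv}
\DeclareMathOperator\RV{RV}

\title{Quantifier Elimination and NIP for the Difference Field of Transseries}
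\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The shift $f(x)\mapsto f(x+1)$ is an automorphism $\sigma$ of the field $\T$ of logarithmic-exponential transseries. The difference field $(\T,\sigma)$ is the natural domain for asymptotic solutions of recurrences. We prove that its first-order theory is decidable, has NIP (the Non-Independence Property), and is distal. These results come from a quantifier elimination in the language of ordered difference fields with names for $x$ and for an explicit family of definable convex sets. We also treat all other substitutions $f\mapsto f\circ g$: the resulting difference field is decidable and NIP if $g$ has exponentiality $0$, and it defines the ring of integers otherwise.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro}

In \cite{Geh17a,Geh17b}, Gehret proved quantifier elimination (QE) and NIP for the asymptotic couple of the field $\T_{\log}$ of logarithmic transseries. This work belongs to a program which seeks to show that asymptotic analysis without oscillation is model-theoretically tame. Its central result, due to Aschenbrenner, van den Dries and van der Hoeven \cite{ADH}, is that the \emph{differential} field $\T$ of transseries has QE in a natural language, is decidable, and has NIP. Here we prove the same three statements for the \emph{difference} field $(\T,\sigma)$, where
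\[
\sigma f(x)=f(x+1);
\]
see Theorems~\ref{QE} and~\ref{NIP}. In particular, there is an algorithm which decides whether a finite system of algebraic difference equations, inequalities and asymptotic side conditions over $\Q(x)$ has a solution in transseries. In Theorem~\ref{dichotomy} we determine exactly which substitutions $f\mapsto f\circ g$ are tame in this sense.

\medskip\noindent
The letters $m,n,r$ always denote natural numbers. We recall the shape of $\T$, and refer to \cite{DMM} or \cite[Appendix A]{ADH} for its construction. For an ordered group $\fM$ of monomials, $\R[[\fM]]$ is the field of formal series with real coefficients and well-based (that is, reverse well-ordered) support in $\fM$. Put $\ell_0=x$, $\ell_{n+1}=\log\ell_n$, and
\[
\fM_{n,0}=\ell_0^{\R}\cdots\ell_n^{\R},\qquad
\fM_{n,m+1}=\ell_n^{\R}\exp\big(\R[[\fM_{n,m}^{\succ1}]]\big).
\]
Then $\T$ is the directed union of the fields $\R[[\fM_{n,m}]]$, and $\T_{\log}$ is the union of those with $m=0$. The field $\T$ is real closed. It carries an exponential function, a derivation $\partial\colon f\mapsto f'$, and for each $g>\R$ an automorphism $f\mapsto f\circ g$ which respects $\exp$ and infinite sums. For example, Stirling's series solves $\sigma y=xy$, and $\exp(2^x)$ solves $\sigma y=y^2$.

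\medskip\noindent
The model theory of valued difference fields was first developed under restrictions on the action of $\sigma$ on the value group \cite{BMS,Azg,Pal}, all of which fail in $\T$. The closest earlier work is that of Durhan and Onay \cite{DO}. They removed these restrictions, eliminated field quantifiers for $\sigma$-henselian fields, and applied this to a coarsening of the valuation on transseries with the shift. Their result is relative to the leading term structure of that coarsening. This structure contains a value group with its automorphism, and a residue field which is again a field of transseries with the shift, so decidability and NIP do not follow. To our knowledge they have not been obtained since. We use both the general theorem of \cite{DO} and the QE of \cite{ADH}.

\medskip\noindent
In Section~\ref{solving} we prove a Hensel lemma for difference polynomials over $\T$. Its point is uniformity: the loss of precision is a power of $x$ that depends only on the order of the equation. It therefore holds in all elementary extensions.

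\medskip\noindent
In Section~\ref{valuegroup} we prove QE for the value group with its automorphism. This structure plays the part of the asymptotic couple. Each real algebraic number $\rho\geq1$ contributes a discrete chain of definable convex subgroups.

\medskip\noindent
In Section~\ref{core} we pass to a saturated model and coarsen the valuation so that $x$ becomes a unit. The residue field, which we call the core field, is complete, and on it $\sigma=\exp\partial$ and $\partial=\log\sigma$. This is how results on differential equations enter, although $\partial$ is not definable in $(\T,\sigma)$. The coarsening imitates a familiar device from mixed characteristic \cite{BMS,Rid}, with $1/x$ in place of the prime $p$.

\medskip\noindent
In Section~\ref{elimination} we assemble the leading term structure from the core field and the value group, by means of an injective hull over $\Q[\sigma]$. This gives QE and decidability. In Section~\ref{sectionNIP} we deduce NIP and distality.

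\medskip\noindent
Section~\ref{other} treats definable sets, other substitutions, and the shift on $\T_{\log}$. Section~\ref{conclusion} collects some questions.

\subsection{Asymptotic Conventions}

The valuation ring $\OO$ of $\T$ is the convex hull of $\R$. We write $\oo$ for its maximal ideal, $v$ for the valuation and $\Gamma_{\T}$ for the value group. As usual, $f\preceq g$, $f\prec g$, $f\asymp g$, $f\sim g$ mean $vf\geq vg$, $vf>vg$, $vf=vg$, $f-g\prec g$, respectively, and $f^\dagger=f'/f$. We freely use the following rules for nonzero $f,g\in\T$, from \cite{ADH}:
\begin{itemize}
\item if $f,g\not\asymp1$, then $f\preceq g\Leftrightarrow f'\preceq g'$ (l'H\^opital's rule);
\item if $f\prec g$, then $f^\dagger<g^\dagger$;
\item if $f\preceq1$ and $g\not\asymp1$, then $f'\prec g^\dagger$; in particular $x^{-2}\prec g^\dagger$.
\end{itemize}
The sequence $(\ell_n)$ is coinitial in $\T^{>\R}$. We put
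\[
I:=\{f:f\prec\ell_n'\text{ for all }n\},
\]
so for nonzero $u\not\asymp1$ we have $u\prec1\Leftrightarrow u'\in I$. Call $g$ \textbf{moderate} if $x^{-n}\preceq g\preceq x^n$ for some $n$.

\begin{fact}\label{taylor}
Let $g\in\T$ be moderate and $f\preceq g$. Then $f'\preceq g/x$, and for all $j\in\Z$ and all $r$,
\[
\sigma^jf-\sum_{k\leq r}\frac{j^k}{k!}f^{(k)}\ \preceq\ x^{-r-1}g.
\]
\end{fact}

\noindent
The first assertion follows from $g^\dagger\preceq1/x$. If $f$ is moderate and $f\not\asymp x^n$ for all $n$, the second is a case of the Taylor approximation theorem of \cite{Man}, which bounds the error by $f^{(r+1)}$; see also \cite[\S6]{DMM}. It is clear if $f\in\R[x]$, or if $f\prec x^{-n}$ for all $n$. Subtracting a polynomial reduces every $f\preceq g$ to these cases.

\subsection{Model Theory Conventions}

Let $\Lambda$ and $\Omega$ be the downward closures in $\T$ of the sequences
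\[
\lambda_n=\sum_{m\leq n}(\ell_0\cdots\ell_m)^{-1}\qquad\text{and}\qquad\omega_n=\sum_{m\leq n}(\ell_0\cdots\ell_m)^{-2},
\]
respectively. Both sets are unions of cosets of $x^{-3}\OO$. We have $\lambda_n=-(\ell_{n+1}')^\dagger$, $\omega_n=-2\lambda_n'-\lambda_n^2$, and $\Omega=\{-2z'-z^2:z\in\T\}$; see \cite[Introduction and \S11.8]{ADH}. Let $L_\partial$ be the language of ordered fields with inversion ($0^{-1}=0$), together with $\partial$ and unary predicates for $\OO,\Lambda,\Omega$.

\begin{fact}[{\cite[15.0.2, 16.0.1, 16.6.3]{ADH}}]\label{adh}
The $L_\partial$-theory of $\T$ is decidable and has QE. Its models are newtonian: every differential polynomial of Newton degree $1$ has a zero in $\OO$.
\end{fact}

\noindent
The solutions $x+c$ ($c\in\R$) of $y'=1$ are conjugate under automorphisms of the differential field $\T$. So this equation isolates a complete $L_\partial$-type.

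\medskip\noindent
Fix a strong limit cardinal of uncountable cofinality, and call a structure \textbf{big} if it is special of that cardinality; see \cite[\S10.4]{Hod}. Every infinite structure in a countable language is elementarily equivalent to a big one. Big structures are $\aleph_1$-saturated, and infinite structures interpreted in them are big. An elementary map between countable subsets of two big structures extends to an isomorphism.

\section{Solving Difference Equations}\label{solving}

We begin with two consequences of Fact~\ref{taylor}.

\begin{lemma}\label{basic}
Let $u,f\in\T^\times$.
\begin{enumerate}
\item If $u\not\asymp1$ and $u^\dagger\prec1$, then $\sigma u-u\sim u'$.
\item If $f>\R$, then $\sigma f>f$. The fixed field of $\sigma$ is $\R$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), $h=\log|u|$ satisfies $1\prec h\prec x$, so $\sigma h-h-h'\preceq x^{-2}h\prec h'$. As $h'=u^\dagger\prec1$, we get $\sigma u/u-1=\exp(\sigma h-h)-1\sim u^\dagger$.

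In (2), some iterated logarithm $u$ of $f$ satisfies $\R<u\prec x$. Then $\sigma u>u$ by (1), so $\sigma f>f$. If the fixed field were larger than $\R$, it would contain an element $>\R$.
\end{proof}

\noindent
For $J\in\N^{r+1}$ put $Y^J=\prod_{j\leq r}(\sigma^jY)^{J_j}$ and $|J|=\sum_jJ_j$. A difference polynomial of order at most $r$ is a finite sum
\begin{equation}\label{poly}
P(Y)=b+\sum_{j\leq r}a_j\sigma^jY+\sum_{|J|\geq2}c_JY^J.
\end{equation}
The aim of this section is the following:

\begin{prop}\label{hensel}
Let $P$ be as in \eqref{poly}, with coefficients in $\T$. Suppose that
\[
\max_j|a_j|\asymp1,\qquad b\preceq x^{-r-1},\qquad c_J\preceq x^{-r-1}a_j\ \text{ whenever }J_j>0.
\]
Then $P$ has a zero in $\OO$.
\end{prop}

\noindent
\emph{Until the end of its proof we fix $\fM=\fM_{n,m}$ and put $F=\R[[\fM]]$, $t=\ell_{n+1}$, $\phi=t'=(\ell_0\cdots\ell_n)^{-1}$, and $\delta=\phi^{-1}\partial$.} Then $\delta t=1$, $\delta\OO\subseteq\oo$ and $x^{-r-1}\prec\phi^r$. Induction on $m$ shows that $F$ is closed under $\partial$ and $\sigma^{\pm1}$. Also $\sigma t-t\in F$.

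As is done for linear differential equations in \cite{vdH}, we allow polynomials in one further logarithm. Let $R$ be the ring of transseries with support in $t^{\N}\fM$. It is closed under $\sigma$ and $\delta$. All powers of $t$ are smaller than all elements of $\fM^{\succ1}$. Hence $R$ consists of the well-based series $\sum_{\fm\in\fM}p_{\fm}(t)\fm$ with $p_\fm\in\R[t]$. For such a series $y\neq0$, let $\fd(y)$ be the largest $\fm$ with $p_\fm\neq0$, and put $\fd(0)=0$. Then $\fd$ is a multiplicatively written valuation, for which $R$ is spherically complete. Note that $\fd(y)\prec1$ iff $y\prec1$.

\begin{lemma}\label{linear}
Let $S=\sum_{j\leq r}a_j\sigma^j\neq0$ with $a_j\in F$, and put $\mu(\fm)=\max_j\fd(a_j\sigma^j\fm)$. There is an increasing bijection $\nu\colon\fM\to\fM$, which we extend by $\nu(0)=0$, such that:
\begin{enumerate}
\item $\phi^r\mu(\fm)\preceq\nu(\fm)$ for all $\fm\in\fM$;
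\item $\fd(Sy)\preceq\nu(\fd y)$ for all $y\in R$;
\item for each nonzero $h\in R$ there is $y\in R$ with $\nu(\fd y)=\fd(h)$ and $\fd(Sy-h)\prec\fd(h)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $\mu$ is a maximum of finitely many increasing bijections of $\fM$, so it is one itself. Let $\fM_1$ be the convex subgroup of moderate monomials. For $\fm\in\fM_1$ we have $\sigma\fm\sim\fm$, so $\mu(\fm_0\fm)=\mu(\fm_0)\fm$ for all $\fm_0\in\fM$. Thus $\mu$ induces an increasing bijection of $\fM/\fM_1$. It suffices to define $\nu$ on each coset $\fm_0\fM_1$, with image $\mu(\fm_0)\fM_1$. Replace $S$ by the operator $\mu(\fm_0)^{-1}S\fm_0$. Then $\max_j|a_j|\asymp1$, and we have to define $\nu$ on $\fM_1$, where $\mu$ is the identity.

Consider the differential operator
\[
B=\sum_{k\leq r}b_k\partial^k,\qquad b_k=\frac1{k!}\sum_{j\leq r}j^ka_j.
\]
Since the Vandermonde matrix is invertible, $\max_k|b_k|\asymp1$. For $\fm\in\fM$ write the operator $B\fm$ as $\sum_{k\leq r}e_k\delta^k$ with $e_k\in F$, and put $\nu_B(\fm)=\max_k\fd(e_k)$. We now use the linear case of the Equalizer Theorem \cite[4.5.1, 6.0.1]{ADH}. It says that for a nonzero linear differential operator over a valued differential field whose derivation maps the maximal ideal into itself, this construction gives an increasing bijection of the value group. Applied to $(F,\delta)$, it shows that $\nu_B$ is an increasing bijection of $\fM$.

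Let $\fm\in\fM_1$. As $\fm^\dagger\prec1$, the operator $\fm^{-1}B\fm=\sum_kb_k(\partial+\fm^\dagger)^k$ lies in $\OO[\partial]\setminus\oo[\partial]$. Moreover
\begin{equation}\label{conj}
\OO[\partial]\subseteq\OO[\delta]\qquad\text{and}\qquad\phi^k\delta^k\in\OO[\partial]\quad(k\in\N).
\end{equation}
Hence $\phi^r\fm\preceq\nu_B(\fm)\preceq\fm$. So $\nu_B(\fM_1)$ is a convex, cofinal and coinitial subset of $\fM_1$, and therefore equals $\fM_1$. Let $\nu$ be the restriction of $\nu_B$. Then (1) holds.

Let $y=\fm(p(t)+\varepsilon)$ with $\fm\in\fM_1$, $0\neq p\in\R[t]$ and $\varepsilon\in R\cap\oo$. Fact~\ref{taylor} gives $\fd(Sy-By)\preceq x^{-r-1}\fm\prec\nu(\fm)$. Therefore
\[
Sy\in\nu(\fm)\big((Dp)(t)+(R\cap\oo)\big),
\]
where $D\in\R[d/dt]$ is the nonzero operator whose coefficients are the residues of the $e_k/\nu(\fm)$. This gives (2). Since $D$ is surjective on $\R[t]$, it also gives (3).
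\end{proof}

\begin{proof}[Proof of Proposition~\ref{hensel}]
Choose $F$ to contain the coefficients of $P$. Write $P=b+S+Q$, where $S$ is the linear part, and take $\nu$ from Lemma~\ref{linear}. Let $y\neq z$ be in $R\cap\oo$. Then $z^J-y^J$ is an $\OO$-linear combination of the $\sigma^j(z-y)$ with $J_j>0$. So
\begin{equation}\label{nonlinear}
\fd\big(Q(z)-Q(y)\big)\ \preceq\ x^{-r-1}\mu\big(\fd(z-y)\big)\ \prec\ \nu\big(\fd(z-y)\big).
\end{equation}
For $y\in R$ consider the ball $\mathcal B_y=\{z\in R:\nu(\fd(z-y))\preceq\fd(P(y))\}$. Since $\fd(b)\prec\phi^r\preceq\nu(1)$, we have $\mathcal B_0\subseteq\oo$. If $\mathcal B_y\subseteq\oo$ and $z\in\mathcal B_y$, then $\fd(P(z))\preceq\fd(P(y))$ by \eqref{nonlinear} and Lemma~\ref{linear}(2), so $\mathcal B_z\subseteq\mathcal B_y$. By spherical completeness and Zorn's lemma, one of the balls $\mathcal B_y$ with $y\in\mathcal B_0$ is minimal among them.

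Suppose $P(y)\neq0$ for this $y$. Lemma~\ref{linear}(3) with $h=-P(y)$, together with \eqref{nonlinear}, gives $z\in R$ with
\[
\fd(P(z))\prec\fd(P(y))=\nu(\fd(z-y)).
\]
Then $z\in\mathcal B_y$ and $y\notin\mathcal B_z$, which contradicts minimality.
\end{proof}

\begin{cor}\label{surjective}
Every nonzero linear difference operator $S$ over $\T$ is surjective on $\T$.
\end{cor}
\begin{proof}
Given $h\in\T$, take $g>0$ sufficiently large and divide $S(gY)-h$ by its largest linear coefficient. Proposition~\ref{hensel} applies to the result.
\end{proof}

\section{The Value Group}\label{valuegroup}

Let $A=\Q[\sigma]$ be the polynomial ring in $\sigma$. A \textbf{prime} is a monic irreducible $p\in A$. The value group $\Gamma_{\T}$ is an ordered $\Q$-vector space and an $A$-module. \emph{In this section we identify it with $\T/\OO$ by the isomorphism $vf\mapsto-\log|f|+\OO$.}

\subsection{The Axioms}

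For each real algebraic $\rho\geq1$ and each $i\in\Z$ we define convex subgroups $U_{\rho,i}\subseteq V_{\rho,i}$ of $\Gamma_{\T}$. They are the images of the following subsets of $\T$:
\[
\begin{array}{c|c|c}
 & U_{\rho,i} & V_{\rho,i}\\ \hline
\rho>1,\ i\geq0 & \rho^xx^i\oo & \rho^xx^i\OO\\
\rho>1,\ i<0 & \rho^xx^{i+1}I & \rho^xx^{i+1}I\\
\rho=1 & x^i\OO & x^{i+1}\OO
\end{array}
\]
We call them the \textbf{named subgroups}, and abbreviate $U_\rho=U_{\rho,0}$ and $V_\rho=V_{\rho,0}$. We have $U_1=0$, and $V_{\rho,i}\subseteq U_{\rho^*,i^*}$ whenever $(\rho,i)<(\rho^*,i^*)$ lexicographically. The only equalities among them are those which follow from $U_{\rho,i}=V_{\rho,i}$ for $i<0$ and $U_{1,i}=V_{1,i-1}$ for all $i$. Let $L_\Gamma$ be the language of ordered $A$-modules with a predicate for each $U_{\rho,i}$ and $V_{\rho,i}$.

Let $p$ be a prime and $W$ one of these predicates, with index $(\rho,i)$. If $p(\rho)=0$, let $W^p$ be obtained from $W$ by replacing $i$ with $i-1$. Otherwise let $W^p=W$. Thus $W\mapsto W^p$ permutes the predicates. An element $\gamma$ is \textbf{$p$-regular} if $\gamma\notin V_\rho\setminus U_\rho$ for every real root $\rho\geq1$ of $p$.

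\begin{definition}
Let $T_\Gamma$ be the $L_\Gamma$-theory whose models $\Gamma$ satisfy the following, for all primes $p$ and all predicates $W$:
\begin{itemize}
\item[(V1)] $\Gamma$ is an ordered $\Q$-vector space with automorphism $\sigma$, and $p\Gamma=\Gamma$;
\item[(V2)] the named subgroups are convex subgroups, $U_1=0$, and exactly the same inclusions hold between them as in $\Gamma_{\T}$;
\item[(V3)] $V_\rho=U_\rho+(V_\rho\cap\ker p)$ for each root $\rho\geq1$ of $p$;
\item[(V4)] if $\gamma$ is $p$-regular, then $\gamma\in W\Leftrightarrow p\gamma\in W^p$;
\item[(V5)] if $\gamma>0$ is $p$-regular, then $(-1)^np\gamma>0$, where $n$ is the number of roots $\rho\geq1$ of $p$ with $\gamma\in V_\rho$.
\end{itemize}
\end{definition}

\noindent
For $a\in\T^\times$, let the \textbf{growth rate} $\gr(a)\in[0,\infty]$ be the standard part of $\sigma a/a$. It depends only on $va$. By Lemma~\ref{basic}(2), $a\preceq b$ implies $\gr(a)\leq\gr(b)$. Since $\gr(\rho^x)=\rho$, it follows that $\gr(u)=1$ implies $\log|u|\prec x$, and hence $u^\dagger\prec1$.

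\begin{lemma}\label{standard}
$\Gamma_{\T}\models T_\Gamma$.
\end{lemma}
\begin{proof}
(V1) follows from Corollary~\ref{surjective}, and (V2) is clear. For (V3), use $p(\sigma)\rho^x=0$ if $\rho>1$, and $(\sigma-1)(x\OO)\subseteq\OO$ if $\rho=1$.

For (V4) and (V5), let $a>\R$ represent a $p$-regular element and put $\rho=\gr(a)\geq1$. A named subgroup with first index $\rho^*$ contains the class of $a$ if $\rho<\rho^*$, and does not if $\rho>\rho^*$. If $\rho=\infty$, then $pa\sim\sigma^{\deg p}a$, which also has growth rate $\infty$. If $\rho<\infty$ and $p(\rho)\neq0$, then $pa\sim p(\rho)a$, and the sign of $p(\rho)$ is given by the parity of the number of real roots $>\rho$. In these two cases both axioms follow.

Suppose $p(\rho)=0$ and write $a=\rho^xu$. Then $u^\dagger\prec1$. By regularity $u\not\asymp1$, and $u\succ x$ if $\rho=1$. Lemma~\ref{basic}(1) gives $(\sigma-\rho)a\sim\rho^{x+1}u'$. This element is infinite, and has growth rate $\rho$ because $u^\dagger$ is moderate. As $\rho$ is a simple root,
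\[
pa\sim p'(\rho)\rho^{x+1}u'.
\]
The sign of $p'(\rho)$ is given by the parity of the number of real roots $>\rho$, and $u'<0$ iff $u\prec1$. This proves (V5).

For (V4), only predicates with first index $\rho$ remain. If $\rho=1$ or $i\geq1$, use l'H\^opital's rule. If $\rho>1$ and $i=0$, use $u\prec1\Leftrightarrow u'\in I$. If $\rho>1$ and $i<0$, we need
\[
u\in x^{i+1}I\ \Longleftrightarrow\ u'\in x^iI.
\]
Both sides hold if $u\preceq x^{i-1/2}$, and both fail if $u\succeq x^{i+1/2}$. Otherwise $\log u\asymp\log x$, so $u'\asymp u/x$.
\end{proof}

\subsection{Extending Embeddings}

\emph{In this subsection $\Gamma$ and $\Gamma^*$ are models of $T_\Gamma$, and $p$ is a prime.} By (V4) for the prime $\sigma$, the named subgroups are submodules. Call $\gamma\in\Gamma$ and $\gamma^*\in\Gamma^*$ \textbf{alike} if they have the same sign and satisfy the same predicates $W$. An $A$-linear map is an $L_\Gamma$-embedding iff each element and its image are alike.

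\begin{lemma}\label{consequences}
The following hold:
\begin{enumerate}
\item If $\gamma,\gamma^*$ are $p$-regular, then they are alike iff $p\gamma,p\gamma^*$ are alike.
\item For each $\gamma$ there is $\tau\in\ker p$ such that $\gamma-\tau$ is $p$-regular and $|\gamma-\tau|\leq|\gamma|$. Consequently $pW=W^p$.
\item If $\rho\geq1$ is a root of $p$, then $V_\rho/U_\rho$ is a nontrivial ordered vector space over the ordered field $\Q(\rho)$, with $\sigma$ acting as $\rho$.
\item $V_{1,n}=\ker(\sigma-1)^{n+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) is immediate from (V4) and (V5). For (2), apply (V3) to the roots of $p$ in decreasing order; then $pW=W^p$ follows from (V1) and (V4).

In (3), $p$ annihilates the quotient by (V3). Every element of $V_\rho\setminus U_\rho$ is $q$-regular for each prime $q\neq p$, and by (V5), $q$ multiplies its sign by that of $q(\rho)$. Factoring into primes gives the claim.

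For (4), the case $n=0$ follows from (V3) and (V5), and the inductive step from (V4).
\end{proof}

\begin{prop}\label{groupQE}
$T_\Gamma$ has QE and is complete.
\end{prop}
\begin{proof}
Let $E$ be a proper submodule of $\Gamma$, let $\Gamma^*$ be $|\Gamma|^+$-saturated, and let $\iota\colon E\to\Gamma^*$ be an embedding. For QE it suffices to extend $\iota$ to a larger submodule. Completeness then follows, as $\{0\}$ is a substructure of every model.

First suppose that $\Gamma/E$ has torsion. Take a prime $p$ such that $E_1:=\{y:py\in E\}\neq E$. Let $\rho_1<\dots<\rho_n$ be its roots $\geq1$, and consider the chain
\[
0\subseteq U_{\rho_1}\subseteq V_{\rho_1}\subseteq\dots\subseteq U_{\rho_n}\subseteq V_{\rho_n}\subseteq\Gamma.
\]
Let $W$ be its first term with $E_1\cap W\not\subseteq E$, and let $W_-$ be the preceding term. We shall choose $y\in(E_1\cap W)\setminus E$ and $y^*\in W^*$ with $py^*=\iota(py)$. Since $\{q:qy\in E\}=pA$, the rule
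\[
z=e+qy\ \longmapsto\ z^*=\iota e+qy^*\qquad(e\in E,\ q\in A)
\]
is then a well-defined $A$-linear extension of $\iota$. If $e\notin W$, then $z$ and $e$ are alike, and so are $z^*$ and $\iota e$. Thus we only have to compare $z$ and $z^*$ when $e\in W$ and $p\nmid q$.

(Case 1) $W=V_\rho$ and $W_-=U_\rho$. Take $y\in(E_1\cap W)\setminus E$. Its class in $V_\rho/U_\rho$ lies outside the image of $E\cap V_\rho$, because $E_1\cap U_\rho\subseteq E$. By (V3) we may change $y$ within its class so that $py=0$. By Lemma~\ref{consequences}(3), saturation and (V3), there is $y^*\in V_\rho^*\cap\ker p$ whose class realizes the corresponding cut over the image of $\iota(E\cap V_\rho)$. Then $z\in V_\rho\setminus U_\rho$ and $z^*\in V_\rho^*\setminus U_\rho^*$ have the same sign. So they are alike.

(Case 2) $W$ is $\Gamma$ or one of the $U_{\rho_j}$. Then all elements of $W\setminus W_-$ are $p$-regular, and likewise in $\Gamma^*$. Take any $y\in(E_1\cap W)\setminus E$. By (V1) or Lemma~\ref{consequences}(2), there is $y^*\in W^*$ with $py^*=\iota(py)$. Now $z\in(E_1\cap W)\setminus E$, so $z\notin W_-$. Hence $z$ is $p$-regular and $pz\notin pW_-$. Since $pW_-$ is a named subgroup, $pz^*=\iota(pz)\notin pW_-^*$. Thus $z^*\in W^*\setminus W_-^*$ is $p$-regular as well. By Lemma~\ref{consequences}(1), $z$ and $z^*$ are alike.

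Now suppose that $\Gamma/E$ is torsion-free. Then $\ker p\subseteq E$ and $pE=E$ for all primes $p$. Take $y\in\Gamma\setminus E$. Ordered $\Q$-vector spaces with a finite strictly increasing chain of proper convex subgroups, starting with $0$, have QE. So by (V2) and saturation there is $y^*\in\Gamma^*$ such that
\begin{equation}\label{alike}
y-e\text{ and }y^*-\iota e\text{ are alike for all }e\in E.
\end{equation}
This property passes from $(y,y^*)$ to $(py,py^*)$. Indeed, given $e\in E$, Lemma~\ref{consequences}(2) provides $e_1\in E$ with $pe_1=e$ such that $y-e_1$ is $p$-regular. Then $y^*-\iota e_1$ is $p$-regular by \eqref{alike}, and Lemma~\ref{consequences}(1) applies. The property also passes to nonzero rational multiples. Hence it holds for $(qy,qy^*)$ for all nonzero $q\in A$, and $y\mapsto y^*$ extends $\iota$ to $E\oplus Ay$.
\end{proof}

\section{The Core Field}\label{core}

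\subsection{The Language and the Axioms}

For a named subgroup $W$, let
\[
\OO_W=\{f:vf\geq\gamma\text{ for some }\gamma\in W\}.
\]
This is a convex valuation ring. For instance, if $\rho>1$, then $f\in\OO_{V_\rho}$ iff $|f|\leq\exp(c\rho^x)$ for some $c\in\R$. Let
\[
L_{\sh}=\{0,1,+,-,\cdot,{}^{-1},<,\sigma,\sigma^{-1},x,\OO,\Lambda,\Omega,(\OO_W)_W\},\qquad T_{\sh}=\Th_{L_{\sh}}(\T).
\]

\begin{lemma}\label{definable}
All primitives of $L_{\sh}$ are definable in $(\T,+,\cdot,\sigma,x)$ without further parameters, by formulas which can be computed.
\end{lemma}
\begin{proof}
The ordering is defined by squares, $\R$ is the fixed field, and $\OO$ is its convex hull. By Lemma~\ref{basic}, $f\in I$ iff $f\prec\sigma u-u$ for all $u$ with $1\prec u\prec x$.

The sets $\Lambda$ and $\Omega$ are the downward closures of
\[
\{-g'/g:g\in\OO\setminus I\}\qquad\text{and}\qquad\{-2z'-z^2:z\in\OO\}.
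\]
By Fact~\ref{taylor}, on $\OO/x^{-5}\OO$ we have $\partial^5=0$ and $\sigma=\exp\partial$. So there $\partial$ agrees with $\sum_{j=1}^4(-1)^{j-1}(\sigma-1)^j/j$. If we use this operator in place of $\partial$, the displayed elements change by elements of $x^{-3}\OO$. This does not affect the downward closures.

The groups $V_{1,n}$ are definable by Lemma~\ref{consequences}(4). Let $\rho>1$ have minimal polynomial $p$, and let $[q_0,q_1]$ be an interval with rational endpoints which contains $\rho$ in its interior and contains no other root. The set
\[
X=\{\gamma>0:p\gamma=0,\ q_0\gamma<\sigma\gamma<q_1\gamma\}
\]
lies in $V_\rho\setminus U_\rho$, and contains the class of $c\rho^x$ for each real $c>0$. So $V_\rho$ is the convex hull of $X\cup-X$, and $U_\rho=\{\gamma:|\gamma|<X\}$. We reach negative indices $i$ by $W^p=pW$. If $W$ has index $(\rho,i)$ with $i\geq1$, it is the convex hull of the set of $p$-regular $\gamma$ with $p\gamma\in W^p$.
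\end{proof}

\noindent
Our axioms mention the derivation as an auxiliary symbol. For a real closed difference field $K$, we regard the multiplicative group $K^{>0}$ as an $A$-module.

\begin{definition}
Let $T^+$ be the theory in $L_{\sh}\cup\{\partial\}$ whose models $K$ satisfy:
\begin{itemize}
\item[(T1)] $K$ is elementarily equivalent to $\T$ in $L_\partial$, and $x'=1$;
\item[(T2)] $\sigma$ is a field automorphism with inverse $\sigma^{-1}$, $\sigma\OO=\OO$, $\sigma x=x+1$, and $\sigma f>f$ for all $f>\OO$;
\item[(T3)] if $i\in\Z$ and $f\preceq x^i$, then $\sigma f-\sum_{k\leq r}f^{(k)}/k!\preceq x^{i-r-1}$ for all $r$;
\item[(T4)] Proposition~\ref{hensel} holds with $K$ in place of $\T$;
\item[(T5)] the $\OO_W$ come from convex subgroups $W$ which make the value group $\Gamma$ of $K$ a model of $T_\Gamma$;
\item[(T6)] $\sigma-1$ is surjective on $K^{>0}$, and every other prime is surjective on $\{f>0:f\asymp1\}$.
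\end{itemize}
\end{definition}

\begin{lemma}
$T^+$ is recursively axiomatized, and $\T\models T^+$.
\end{lemma}
\begin{proof}
The first claim follows from Fact~\ref{adh}. For the second, only (T6) remains. We take logarithms. By Corollary~\ref{surjective}, $\sigma-1$ is surjective on $\T$. Let $p$ be another prime, let $b\in\OO$, and take $a\in\T$ with $pa=b$. Subtract from $a$ a real linear combination of the $\rho^x$, for the roots $\rho>1$ of $p$, so that $a+\OO$ is $p$-regular. Then $a\in\OO$ by (V5).
\end{proof}

\subsection{Coarsening}

\emph{In the rest of this section $K$ is a big model of $T^+$.} Put
\[
\dot\OO=\bigcup_nx^n\OO,\qquad\dot\oo=\bigcap_nx^{-n}\OO,\qquad\kk=\dot\OO/\dot\oo.
\]
Then $\dot\OO$ is a convex, hence henselian, valuation ring of $K$ with maximal ideal $\dot\oo$. We write $w$ for its valuation and call $\kk$ the \textbf{core field}. It inherits an ordering, the maps $\sigma$ and $\partial$, and the element $x$. It also inherits the predicates $\OO,\Lambda,\Omega$, since these are unions of cosets of $\dot\oo$.

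The \textbf{leading term structure} $\RV$ is the group $K^\times/(1+\dot\oo)$ with a zero added. It is equipped with $\sigma$, the comparison of $w$-values, and the ternary relation induced by addition. The quotient map is denoted by $\rv$. The ternary relation is determined by the multiplication, the comparison of values, and the addition of the field $\kk\subseteq\RV$.

\begin{fact}[{\cite[Theorem 7.3]{DO}; see also \cite[Fact 2.4.4]{HR}}]\label{do}
The theory of $\sigma$-henselian valued difference fields of residue characteristic zero eliminates field quantifiers relative to $\RV$. In particular, let $\iota\colon E\to E^*$ be an isomorphism between difference subfields of two such fields. If there is an isomorphism $h\colon\RV\to\RV^*$ with $h\circ\rv=\rv\circ\,\iota$ on $E$, then $\iota$ is elementary.
\end{fact}

\noindent
Here \emph{$\sigma$-henselian} means that for each $\sigma$-hensel configuration $(P,a)$ with associated value $\gamma$, there is a zero $y$ of $P$ with $w(y-a)=\gamma$; see \cite[\S4]{DO}. We only need the following consequence of the definition of such a configuration. If $wg=\gamma$, then $P(a+gY)/P(a)$ has the form \eqref{poly} with
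\begin{equation}\label{config}
b=1,\qquad\min_jw(a_j)=0,\qquad w(c_J)>w(a_j)\ \text{ whenever }c_J\neq0\text{ and }J_j>0.
\end{equation}

\begin{lemma}\label{sigmahensel}
Every $P$ over $K$ satisfying \eqref{config} has a zero $y$ with $wy=0$. Hence $(K,w)$ is $\sigma$-henselian, and every nonzero linear difference operator over $\kk$ is surjective.
\end{lemma}
\begin{proof}
Divide $P(x^nY)$ by its largest linear coefficient. Since $wx=0$, the result satisfies the hypotheses in (T4) when $n$ is large. So $P$ has a zero $y\in\dot\OO$. As $P(\dot\oo)\subseteq1+\dot\oo$, we have $wy=0$.
\end{proof}

\begin{lemma}\label{lift}
The residue map $\dot\OO\to\kk$ has a section $s\colon\kk\to K$ which is an $L_\partial$-embedding.
\end{lemma}
\begin{proof}
Any section which is a field embedding preserves the ordering and the three predicates. By \cite[7.1.3]{ADH}, a section which is an embedding of differential fields exists if $(K,w,\partial)$ is differential-henselian. By \cite[7.2.1]{ADH}, it suffices for this to find a zero in $\dot\OO$ of each differential polynomial $P$ over $\dot\OO$ whose reduction modulo $\dot\oo$ has degree $1$.

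Let $P$ have order at most $r$, and let $a$ be its largest linear coefficient, so $wa=0$. The Newton degree of $P(x^nY)$ is the eventual degree of its dominant part when it is rewritten in terms of $\delta=\phi^{-1}\partial$, for decreasing active $\phi\preceq1$ \cite[\S11.1]{ADH}. Such $\phi$ satisfy $\phi\succ x^{-2}$ and \eqref{conj}. So after rewriting, the largest linear coefficient is $\succeq x^{n-2r}a$, the nonlinear coefficients lie in $\dot\oo$, and the constant term is $P(0)$. Thus for large $n$ the Newton degree is $1$. By Fact~\ref{adh}, $P$ has a zero in $x^n\OO$.
\end{proof}

\begin{prop}\label{coreiso}
Let $K^*$ be another big model of $T^+$, and let $\iota\colon E\to E^*$ be an isomorphism between countable $L_{\sh}$-substructures of $K$ and $K^*$. Then the induced map $\kk_E\to\kk_{E^*}$ of $w$-residue fields extends to an isomorphism $\theta\colon\kk\to\kk^*$ of ordered difference fields.
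\end{prop}
\begin{proof}
The images of the sets $x^{-n}\OO$ form a basis at $0$ for a Hausdorff field topology on $\kk$, which is complete by $\aleph_1$-saturation. Since $\partial$ maps $x^i\OO$ into $x^{i-1}\OO$, the ring $\Q[[\partial]]$ acts on $\kk$ by continuous maps. Axiom (T3) says that $\sigma$ acts as $\exp\partial$. Therefore
\begin{equation}\label{explog}
\sigma=\sum_{n\geq0}\frac{\partial^n}{n!},\qquad\partial=\sum_{n\geq1}\frac{(-1)^{n-1}}n(\sigma-1)^n\qquad\text{on }\kk.
\end{equation}

The map $\kk_E\to\kk_{E^*}$ preserves $x$ and $\OO$. So it extends by continuity to an isomorphism $\hat\iota$ between the closures of these fields in $\kk$ and $\kk^*$. It commutes with $\sigma$. It preserves $\OO,\Lambda,\Omega$, because these sets are clopen, and it preserves the ordering, because the set of positive elements is clopen in $\kk^\times$. By \eqref{explog}, the closures are differential fields and $\hat\iota$ commutes with $\partial$. Thus $\hat\iota$ is an $L_\partial$-isomorphism.

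Let $\kk_0$ be the countable differential field generated by $\kk_E$, and take sections $s,s^*$ as in Lemma~\ref{lift}. By Fact~\ref{adh}, the map $s^*\hat\iota s^{-1}$ on $s(\kk_0)$ is $L_\partial$-elementary. It therefore extends to an $L_\partial$-isomorphism $K\to K^*$. This isomorphism sends $s(x)\sim x$ to $s^*(x)\sim x$, so it maps $\dot\OO$ onto $\dot\OO^*$. It induces an isomorphism $\theta\colon\kk\to\kk^*$ of ordered valued differential fields which agrees with $\hat\iota$ on $\kk_0$. As $\theta$ is continuous, it commutes with $\sigma$ by \eqref{explog}.
\end{proof}

\section{Quantifier Elimination}\label{elimination}

In this section we prove the main result:

\begin{thm}\label{QE}
$T_{\sh}$ has QE and is decidable. A sentence in the language of difference fields with the constant $x$ holds in $\T$ iff it is provable from $T^+$.
\end{thm}

\noindent
\emph{For the remainder of the section $K$ and $K^*$ are big models of $T^+$.} Let $M=K^{>0}/(1+\dot\oo)$ be the positive part of $\RV$. It is an ordered $\Q$-vector space and an $A$-module, and \emph{we write it additively}. The valuation $v$ induces a surjective, weakly decreasing, $A$-linear map $v\colon M\to\Gamma$. The convex submodule $N=\kk^{>0}$ of $M$ is the preimage of the convex hull of $\Z v(x)$. Put
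\[
\Gamma_0=\bigcup_nV_{1,n},\qquad H=v^{-1}(\Gamma_0).
\]
Then $H$ is a convex submodule of $M$. Since $\sigma x\sim x$, Lemma~\ref{consequences}(4) gives $v(N)\subseteq V_1$ and
\begin{equation}\label{hull}
H=\{u\in M:(\sigma-1)^nu\in N\text{ for some }n\}.
\end{equation}
The next lemma shows that $H$ is an injective hull of $N$, and that its ordering is determined by that of $N$.

\begin{lemma}\label{injective}
If $u\in M\setminus N$, then $u$ and $(\sigma-1)u$ have the same sign. Every nonzero submodule of $H$ meets $N$ nontrivially. The $A$-module $H$ is injective.
\end{lemma}
\begin{proof}
Let $u>N$ be the class of $f$. Then $f/x>\OO$, so $\sigma f/f>1+1/x$ by (T2). Hence $(\sigma-1)u>0$. This proves the first claim, and the second follows by \eqref{hull}.

As $A$ is a principal ideal domain, it remains to show that $pH=H$ for all primes $p$. For $p=\sigma-1$ this follows from (T6) and \eqref{hull}. Any other prime is invertible modulo each $(\sigma-1)^n$, so it is surjective on $\Gamma_0$. By (T6) it is surjective on the kernel of $v$, and hence on $H$.
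\end{proof}

\begin{prop}\label{elementary}
Every isomorphism $\iota\colon E\to E^*$ between countable $L_{\sh}$-substructures of $K$ and $K^*$ is elementary in the language of difference fields.
\end{prop}
\begin{proof}
Take $\theta\colon\kk\to\kk^*$ from Proposition~\ref{coreiso}. The map $\iota$ induces an $L_\Gamma$-isomorphism between the $\Q$-spans of the value groups of $E$ and $E^*$. By Proposition~\ref{groupQE}, this extends to an isomorphism $\chi\colon\Gamma\to\Gamma^*$. Let $G\subseteq M$ be the $\Q$-span of the image of $E^{>0}$. Then $\iota$ induces an isomorphism $h_0\colon G\to G^*$ of $A$-modules with $vh_0=\chi v$ on $G$. We extend $h_0$ in three steps.

(Step 1) If $u\in G\cap N$, then a positive integer multiple of $u$ lies in $\kk_E^{>0}$, so $h_0u=\theta u$. Thus $h_0$ and $\theta$ combine to an $A$-linear map $h_1\colon G+N\to M^*$. By \eqref{hull}, it maps $(G+N)\cap H$ into $H^*$.

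(Step 2) Since $H^*$ is injective, the restriction of $h_1$ to $(G+N)\cap H$ extends to an $A$-linear map $h_2\colon H\to H^*$. Its kernel meets $N$ trivially, so it is zero by Lemma~\ref{injective}. Its image is then an injective module, hence a direct summand of $H^*$. The image contains $N^*$, so any complement is zero by the same lemma. Thus $h_2$ is bijective.

For $u\in H$, let $n$ be least with $(\sigma-1)^nu\in N$. Then $u$ has the sign of $(\sigma-1)^nu$. The same holds for $h_2u$, with the same $n$. Since $\theta$ preserves the ordering, so does $h_2$.

(Step 3) The maps $h_1$ and $h_2$ combine to an $A$-linear map $h_3\colon G+H\to M^*$. By injectivity of $H^*$ there is an $A$-linear retraction $\pi\colon M^*\to H^*$, and $\pi h_3$ extends to an $A$-linear map $\eta\colon M\to H^*$. The maps $\pi$ and $v$ identify $M^*$ with $H^*\times\Gamma^*/\Gamma_0^*$. So we can define an $A$-linear map $h\colon M\to M^*$ by
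\[
\pi(hu)=\eta(u),\qquad v(hu)\equiv\chi(vu)\pmod{\Gamma_0^*}.
\]
Then $h$ extends $h_3$. It restricts to an isomorphism of ordered groups $H\to H^*$, and it induces an isomorphism of ordered groups $M/H\to M^*/H^*$. As $H$ and $H^*$ are convex, $h$ is an isomorphism of ordered $A$-modules.

Finally, extend $h$ to $\RV$ so that it fixes $0$ and $\rv(-1)$ and is multiplicative. It commutes with $\sigma$, restricts to the field isomorphism $\theta$ on $\kk$, and preserves the comparison of $w$-values. So it is an isomorphism $\RV\to\RV^*$, and $h\circ\rv=\rv\circ\,\iota$ on $E$. Now apply Lemma~\ref{sigmahensel} and Fact~\ref{do}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{QE}]
Let $K=K^*$ be a big model of the complete theory of $\T$ in $L_{\sh}\cup\{\partial\}$. By Proposition~\ref{elementary} and Lemma~\ref{definable}, finite tuples from $K$ with the same quantifier-free $L_{\sh}$-type have the same $L_{\sh}$-type. Since $K$ is $\aleph_1$-saturated, $T_{\sh}$ has QE.

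Now let $K$ and $K^*$ be arbitrary big models of $T^+$. Both contain $\Q(x)$ as an $L_{\sh}$-substructure, and we claim that these substructures are isomorphic. The ordering and $\OO,\Lambda,\Omega$ agree because $x'=1$ isolates an $L_\partial$-type. The action of $\sigma$ is given by (T2). The $\OO_W$ agree because $v(x)$ is a nonzero element of $V_1$, the smallest nonzero named subgroup. By Proposition~\ref{elementary}, $K$ and $K^*$ satisfy the same sentences of the language of difference fields with $x$.

Hence $T^+$ decides every such sentence, in accordance with its truth in $\T$. Searching for a proof of the sentence or of its negation is a decision procedure. By Lemma~\ref{definable} it extends to $L_{\sh}$.
\end{proof}

\section{NIP}\label{sectionNIP}

A formula $\varphi(y,z)$ has the \textbf{independence property} if in some model there are tuples $(a_n)_{n\in\N}$ and $(b_X)_{X\subseteq\N}$ such that $\varphi(a_n,b_X)$ holds exactly when $n\in X$. A theory has \textbf{NIP} if no formula has this property. A theory with NIP is \textbf{distal} \cite{Sim} if the following holds in its models. Suppose $\mathcal I_1+(a)+\mathcal I_2$ is an indiscernible sequence, where $\mathcal I_1,\mathcal I_2$ are nonempty and have no endpoints, and suppose $\mathcal I_1+\mathcal I_2$ is indiscernible over a set $C$. Then the whole sequence is indiscernible over $C$. For the asymptotic couple of $\T_{\log}$, distality was proved in \cite{GK}.

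\begin{thm}\label{NIP}
$T_{\sh}$ and $\Th(\T,+,\cdot,\sigma)$ have NIP and are distal.
\end{thm}

\noindent
Let $L_{\mathrm{cv}}=L_{\sh}\setminus\{\sigma,\sigma^{-1}\}$. For a tuple $y$, put $\nabla_ry=(\sigma^{-r}y,\dots,\sigma^ry)$. Since $\sigma$ commutes with the field operations, Theorem~\ref{QE} has the following consequence.

\begin{cor}\label{jets}
Every $L_{\sh}$-formula $\varphi(y)$ is equivalent in $T_{\sh}$ to $\varphi_0(\nabla_ry)$, for some $r$ and some quantifier-free $L_{\mathrm{cv}}$-formula $\varphi_0$.
\end{cor}

\noindent
The remaining argument is the one used for fields with operators in \cite[\S7]{ACGZ}.

\begin{proof}[Proof of Theorem~\ref{NIP}]
The $L_{\mathrm{cv}}$-reduct of $\T$ is a real closed field expanded by a constant and by convex sets. Its theory is weakly o-minimal by \cite{BP}. Hence it has NIP and is distal; see \cite[\S2]{Sim} and \cite[\S1]{ACGZ}.

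Suppose $\varphi(y,z)$ is equivalent to $\varphi_0(\nabla_ry,\nabla_rz)$. Applying $\nabla_r$ to a witness of the independence property for $\varphi$ would give one for $\varphi_0$. So $T_{\sh}$ has NIP.

By Corollary~\ref{jets}, a sequence $(a_i)$ is $L_{\sh}$-indiscernible over $C$ iff for every $r$ the sequence $(\nabla_ra_i)$ is $L_{\mathrm{cv}}$-indiscernible over $\bigcup_{j\in\Z}\sigma^jC$. So distality passes from the reduct to $T_{\sh}$. Both properties are unaffected by naming a constant and by extensions by definitions, and Lemma~\ref{definable} completes the proof.
\end{proof}

\section{Other Results}\label{other}

\subsection{Definable Sets}

\emph{In this subsection, definable means definable with parameters in $(\T,+,\cdot,\sigma)$.}

\begin{cor}\label{constants}
Every definable subset of $\R^n$ is semialgebraic. In particular, none of $\Z$, $\exp$ and $\partial$ is definable.
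\end{cor}
\begin{proof}
For $c\in\R^n$, the tuple $\nabla_rc$ consists of copies of $c$. Each convex subset of $\T$ is the trace of an interval in a suitable real closed extension. So by Corollary~\ref{jets}, a definable subset of $\R^n$ is the trace of a semialgebraic set over such an extension. Traces of this kind are semialgebraic over $\R$ by \cite{MS}. For the claim about $\partial$, note that $e^c=\sigma y/y$ whenever $c\in\R$, $y\neq0$ and $y'=cy$.
\end{proof}

\begin{cor}
If $X\subseteq\T$ is definable, then some interval $(f,+\infty)$ is contained in $X$ or disjoint from $X$.
\end{cor}
\begin{proof}
If $y\geq\exp(e^{x^2})$, then $\gr(\log y)=\infty$, so $\sigma y>y^n$ for all $n$. Hence, as $y\to+\infty$ in $\T$, the ratio of a nonzero polynomial in $\nabla_ry$ to its lexicographically leading term tends to $1$. So each rational function of $\nabla_ry$ over $\T$ has eventually constant sign and has a limit in $\T\cup\{\pm\infty\}$. The unary predicates of $L_{\mathrm{cv}}$ define clopen convex sets. Thus every atomic $L_{\mathrm{cv}}$-formula has an eventually constant truth value at $\nabla_ry$, and Corollary~\ref{jets} applies.
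\end{proof}

\subsection{Other Substitutions}

The set $\T^{>\R}$ is a group under composition. For $g>\R$ there is a unique $e(g)\in\Z$, the \textbf{exponentiality} of $g$, such that $\ell_n\circ g\sim\ell_{n-e(g)}$ for all large $n$. We have $e(f\circ g)=e(f)+e(g)$, and $e(f)<e(g)$ implies $f\prec g$; see \cite{DMM,Edg}. For example, $x+1$, $2x$ and $x^2$ have exponentiality $0$, and $e^x$ has exponentiality $1$. Durhan and Onay \cite{DO} pointed out that their method does not apply to $g=e^x$. Part (2) below shows that this case is in fact wild.

\begin{thm}\label{dichotomy}
Let $g\in\T^{>\R}$ and $\tau f=f\circ g$.
\begin{enumerate}
\item If $e(g)=0$, then $\Th(\T,+,\cdot,\tau)$ is decidable, has NIP, and is distal.
\item If $e(g)\neq0$, then $\Z$ is definable without parameters in $(\T,+,\cdot,\tau)$. So its theory is undecidable and has the independence property.
\end{enumerate}
\end{thm}
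\begin{proof}
(1) If $g=x$, the structure is a pure real closed field. Otherwise, Edgar's theorem on Abel's equation \cite[\S4]{Edg} gives $u\in\T^{>\R}$ with $u\circ g=u\pm1$. Then $f\mapsto f\circ u$ is an isomorphism $(\T,\sigma^{\pm1})\to(\T,\tau)$, and Theorems~\ref{QE} and~\ref{NIP} apply.

(2) Replacing $\tau$ by its inverse, we may assume that $e(g)>0$. Then $\tau f\succ f$ for $f\succ1$, and $\tau f\prec f$ for nonzero $f\prec1$. So the fixed field is $\R$, and $\oo$ is definable. For $y\in\T$ put
\[
Z(y)=\{c\in\R^{>0}:y\in(\tau-c)\oo\}.
\]
We first find $h\in\oo$ with $Z(h)=\emptyset$. Write $g_n=\tau^nx=c_n\fg_n(1+\varepsilon_n)$, where $c_n\in\R^{>0}$, $\fg_n$ is a monomial and $\varepsilon_n\prec1$. Let $S_n$ be the monoid generated by the support of $\varepsilon_n$; it is well-based. For real $a>0$, the support of $g_n^{-a}$ lies in $\fg_n^{-a}S_n$. For $m<n$, the set of $a>0$ with $(\fg_m/\fg_n)^a\in S_m$ is well-ordered, hence countable. So we can fix $a>0$ such that $\fg_n^{-a}$ is not in the support of $g_m^{-a}$ whenever $m<n$. Put $h=x^{-a}$.

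Suppose $\tau f-cf=h$ with $f\prec1$ and $c\in\R^{>0}$. Then $f\asymp h$, and for each $n$,
\[
f=-\sum_{m\leq n}c^{-m-1}g_m^{-a}+c^{-n-1}\tau^{n+1}f,\qquad\tau^{n+1}f\prec g_n^{-a}.
\]
Hence every $\fg_n^{-a}$ is in the support of $f$. But $e(\fg_n^a)=n\,e(g)$ is unbounded, whereas the infinite monomials of any $\fM_{k,m}$ have exponentiality at most $m$. This contradiction shows that $Z(h)=\emptyset$.

For a real polynomial $q$ we have $q(\tau)h\equiv q(c)h$ modulo $(\tau-c)\oo$. So $Z(q(\tau)h)$ is the set of positive roots of $q$. Thus the definable family $(Z(y))_{y\in\T}$ contains all finite subsets of $\R^{>0}$. It follows that a real number is a positive integer iff it belongs to some $Z(y)$ with the property that $c-1\in Z(y)$ for all $c\in Z(y)\setminus\{1\}$.
\end{proof}

\subsection{Logarithmic Transseries}

The field $\T_{\log}$ is closed under $\sigma^{\pm1}$. By Lemma~\ref{basic}, the map $\psi\colon vf\mapsto v(f^\dagger)$ of its asymptotic couple is also given by $vf\mapsto v(\sigma f/f-1)$, for nonzero $f\not\asymp1$. So the structure studied in \cite{Geh17b} is interpretable in $(\T_{\log},\sigma)$. Our method reduces the shift on $\T_{\log}$ to the derivation.

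\begin{prop}
Every formula $\varphi(y)$ of the difference field $(\T_{\log},\sigma,x)$ is equivalent to $\varphi_0(\nabla_ry)$ for some $r$ and some formula $\varphi_0$ of the differential field $(\T_{\log},\partial,x)$. Each of NIP and decidability passes from the differential field to the difference field.
\end{prop}
\begin{proof}
The ordering and $\OO$ are definable in the differential field. Let $T^{\log}$ consist of $\Th(\T_{\log},\partial,x)$, (T2), (T4), and the axioms
\[
\sigma f-\sum_{k\leq r}f^{(k)}/k!\preceq x^{-r-1}f\qquad\text{for all }f.
\]
These last axioms hold in $\T_{\log}$ because its nonzero elements are moderate. Axiom (T4) holds there because the ring $R$ of Section~\ref{solving} lies in $\T_{\log}$ when $m=0$. The proof of Lemma~\ref{sigmahensel} applies to all models of $T^{\log}$.

Let $\Phi$ be an isomorphism of differential fields between two such models, with $\Phi x=x$. For $f\neq0$, the displayed axioms give $\Phi(\sigma f)/\sigma(\Phi f)\in1+\dot\oo$. So $\Phi$ induces an isomorphism of leading term structures, including their automorphisms. By Fact~\ref{do}, its restriction to a difference subfield on which it commutes with $\sigma$ is elementary for difference fields.

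Any two big models of $T^{\log}$ admit such a $\Phi$. Restricting it to $\Q(x)$ shows that $T^{\log}$ decides all sentences about the difference field, which gives the claim on decidability. Next let $a,a^*$ be finite tuples in big models such that $(\sigma^ja)_{j\in\Z}$ and $(\sigma^ja^*)_{j\in\Z}$ have the same differential type over $x$. Then $\Phi$ can be chosen to map the first family to the second, so $a$ and $a^*$ have the same difference type over $x$. Compactness now gives $\varphi_0$, and NIP transfers as in Section~\ref{sectionNIP}.
\end{proof}

\section{Conclusion}\label{conclusion}

The following questions are not settled here.

\begin{enumerate}
\item Does $(\T,\partial,\sigma)$ have NIP? It defines the real exponential field, by the proof of Corollary~\ref{constants}. Is it decidable relative to that field?
\item Is there a natural axiomatization of $\Th(\T,+,\cdot,\sigma)$ which avoids the auxiliary derivation? Do difference polynomials over $\T$ have the intermediate value property?
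\item Is $(\T,\sigma)$ model complete in a finite sublanguage of $L_{\sh}$ containing the language of difference rings?
\item Is there a Hardy field, closed under $x\mapsto x\pm1$, which is elementarily equivalent to $(\T,\sigma)$?
\item Is there a primitive recursive decision procedure for $T_{\sh}$?
\end{enumerate}

\end{document}
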